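# Spiral waves in the three-species Lotka–Volterra competition–diffusion system

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the result

Consider the cyclic (May–Leonard) competition system on the plane,

$$\partial_tu_i=\Delta u_i+u_i\big(1-u_i-(\beta+\alpha)u_{i+1}-(\beta-\alpha)u_{i-1}\big),\qquad i\in\mathbb Z/3,\quad \beta>1. \tag{1}$$

For small $\alpha>0$, each single-species state is stable, and species $i+1$ invades species $i$ through a planar front of speed $c=c(\alpha,\beta)>0$. Ei–Ikota–Mimura [EIM] and Murakawa–Ninomiya [MN] observed rotating spirals in simulations of such systems. We prove that spiral waves exist.

**Previous results.**

- Salort, Terracini, Verzini and Zilio [STVZ] constructed rotating spirals in the limit of infinite competition, for linear reactions.
- Li and Terracini [LT] treated logistic reactions in a disc. Their rotating waves either bifurcate with small amplitude from the unstable coexistence state, or are forced by rotating boundary data.
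- Spadaro, Verzini and Zilio [SVZ] proved that the asymmetry selects the rotation speed on a circle, in the limit of infinite competition.
- For general reaction–diffusion systems on the plane, Sandstede and Scheel [SS] record that existence has been proved only for gauge-symmetric equations of Ginzburg–Landau type [KH, Ha] and near a Hopf bifurcation [Sc].
- Spirals of the geometric law "velocity = constant − curvature" are well understood [BCF, FIM, LS]. This law is applied formally to spirals with a triple-junction core in [Ta].

To my knowledge, no spiral wave of (1) on the plane was known for any parameter values.

**Theorem.** *There is a set $\mathcal E\subset(1,\infty)$, with finitely many points in each bounded interval, such that the following holds for every $\beta\in(1,\infty)\setminus\mathcal E$. For all sufficiently small $\alpha>0$, system (1) has a bounded positive solution $u=U(r,\theta+\omega t)$ on $\mathbb R^2\times\mathbb R$ with these properties.*

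1. *(Core.) $U_{i+1}(r,\theta+2\pi/3)=U_i(r,\theta)$. As $\alpha\to0$, $U$ converges locally uniformly to a stationary triple junction.*
2. *(Archimedean far field.) There are $k>0$, a $2\pi$-periodic wave train $U_\infty(\omega t+k\xi)$ solving (1) on the line, and a smooth function $\Theta$, such that*
$$\Theta'(r)\to k,\qquad \|U(r,\Theta(r)+\cdot)-U_\infty\|_{C^2(S^1)}\to0\qquad(r\to\infty).$$
3. *(Large amplitude.) $\max U_{\infty,i}\to1$ and $\min U_{\infty,i}\to0$ as $\alpha\to0$.*
4. *(Selection.) $\omega=(\Omega_*+o(1))c^2$ and $k=(\Omega_*+o(1))c$ as $\alpha\to0$.*

Here $\Omega_*$ is the Burton–Cabrera–Frank constant, defined in Lemma 4.1 and numerically about $0.331$. The case $\alpha<0$ follows by reflection. I do not prove that $\mathcal E$ is empty, and I do not treat large asymmetry or stability.

**Method.** Following [SVZ], cyclic equivariance reduces the pattern to a single interface. The overdetermined condition on that interface selects $\omega$ by monotonicity, which resembles the selection in [SVZ]. Section 4 does this for a curved interface. The plane also requires a nondegenerate core, constructed in Section 3. Section 5 glues the core to the interfaces, in the tradition of [DKW], with a feedback condition in place of the usual orthogonality conditions. Section 6 identifies the far field.

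## 2. Preliminaries

Rescale $x$ by $\sqrt{\beta-1}$ and $t$ by $\beta-1$, and put $\gamma=\alpha/(\beta-1)$. The assertions of the theorem are invariant under this scaling. The system becomes $u_t=\Delta u+F(u)+\gamma G(u)$, where

$$F_i=u_i(u_i-P),\qquad P=\frac{\beta S-1}{\beta-1},\qquad S=\sum_iu_i,\qquad G_i=u_i(u_{i-1}-u_{i+1}).$$

With $\nu=1-1/\beta$ we have $S=1-\nu+\nu P$. We also allow $\beta=1$. In that case, by definition, $u$ takes values in $\{S=1\}$, perturbations take values in $\{S=0\}$, and $P=|u|^2$. In Sections 2 and 3, a *solution* means a bounded solution of $\Delta u+F(u)=0$ on $\mathbb R^2$ with $\inf S>0$. We write $L_u=\Delta+F'(u)$.

Let $x=(s,z)$ and $\ell u=u_2-u_1$. Let $\sigma\mathbf e_i=\mathbf e_{i+1}$, and let $\mathcal R$ be rotation by $2\pi/3$. A map $u$ is

- *equivariant* if $u(\mathcal Rx)=\sigma u(x)$;
- *even* if $z\mapsto-z$ exchanges $u_1,u_2$ and preserves $u_3$;
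- *symmetric* if it is both.

The letters $C,\delta$ denote positive constants that may change. We use two standard facts.

**(L)** If $m$ and $v\ge0$ are bounded on $\mathbb R^2$ and $\operatorname{div}(m^2\nabla v)\ge0$, then $m\nabla v=0$ [BCN]. To see this, test with $\zeta^2v$, where $\zeta\to1$ are cutoffs with $\int|\nabla\zeta|^2\to0$.

**(MP)** Let $M(x)$ be a bounded matrix with nonnegative off-diagonal entries. Suppose a bounded $\xi$ satisfies $\xi\ge\delta$ and $\Delta\xi+M\xi\le-\delta$ componentwise in a domain. Then every bounded $w$ with $\Delta w+Mw=0$ that is nonnegative on the boundary is nonnegative. (Consider the least $t\ge0$ with $w+t\xi\ge0$.) By reflection, a component of $w$ and $\xi$ may instead satisfy a Neumann condition on a flat part of the boundary.

**Lemma 2.1.** *Every solution satisfies $u_i\ge0$, $\frac3{1+2\beta}\le S\le1$ and $\frac1{1+2\beta}\le P\le1$.*

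*Proof.* Let $\beta>1$. We have $-\Delta S=|u|^2-PS\ge S(S/3-P)$. At almost-minima of $S$ this gives the lower bound for $S$, hence for $P$. Since $u_i(u_i-P)>0$ when $u_i<0$, we get $u_i\ge0$. Then $-\Delta S\le S(S-P)$ gives $S\le1$. For $\beta=1$, start from $P\ge1/3$. ∎

**The planar front.** We quote the following facts on two-species bistable fronts from [K, KF] and [VVV, Chapters 3–5].

For $\beta>1$ there is an even solution $H(z)$ with $H_3=0$ and $H_1'<0<H_2'$. It converges exponentially to $\mathbf e_1$ at $-\infty$ and to $\mathbf e_2$ at $+\infty$. On bounded uniformly continuous functions, its two-species linearization has the algebraically simple eigenvalue $0$, with eigenfunction $H'$. The remaining spectrum lies in $\{\operatorname{Re}\le-\delta\}$. The adjoint eigenfunction $\Psi$, normalized by $\int\Psi\cdot H'=1$, satisfies $\Psi_1<0<\Psi_2$. The monotone front and its speed are unique and depend $C^1$ on the coefficients.

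For $\beta=1$ we use the Allen–Cahn front $H=(1,e^z,0)/(1+e^z)$. In all cases the third row of $L_0=\partial_z^2+F'(H)$ is $(\partial_z^2-P(H))\phi_3$. By Lemma 2.1, the same spectral description therefore holds for $L_0$.

**Lemma 2.2.** *Let $\mu\ge0$. A bounded function on $\mathbb R^2\times\mathbb R$ satisfying either*

$$\varphi_t=\Delta\varphi+F'(\mathbf e_i)\varphi-\mu\varphi\qquad\text{or}\qquad\varphi_t=\varphi_{ss}+L_0\varphi-\mu\varphi-H'(z)\,\ell\varphi(s,0,t)$$

*vanishes.*

*Proof.* The eigenvalues of $F'(\mathbf e_i)$ are negative, which settles the first equation. For the second, let $\Pi$ be the spectral projection of $L_0$ onto $H'$. Then $(1-\Pi)\varphi$ is bounded for all time and evolves by an exponentially decaying semigroup, so it vanishes. Hence $\varphi=a(s,t)H'$, with $a_t=a_{ss}-(\mu+\ell H'(0))a$. Since $\ell H'(0)>0$, we get $a=0$. ∎

**Lemma 2.3.** *An even solution with $u_3=0$ that tends uniformly to $\mathbf e_1,\mathbf e_2$ as $z\to-\infty,+\infty$ equals $H$.*

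*Proof.* We use the sliding method [BHM]. For $t\ge0$ put

$$w=\big(u_1-H_1(z+t),\ H_2(z+t)-u_2\big).$$

This satisfies $\Delta w+Mw=0$ with positive off-diagonal entries. (For $\beta=1$, $w_1=w_2$ satisfies a scalar equation.) Fix $R$ large. Then (MP) applies, with constant $\xi$, on $\{z>R\}$ and on $\{z<-R-t\}$. So $w\ge0$ as soon as $w\ge0$ on the strip $-R-t\le z\le R$.

This holds for large $t$. Indeed, where $z\le-t/2$, $u$ is close to $\mathbf e_1$. On the rest of the strip, $H(z+t)$ is close to $\mathbf e_2$, while $1-u_2\ge u_1\ge\delta$ by Harnack's inequality.

Suppose $w\ge0$ for some $t>0$. On $z=0$ we have $w_1+w_2=\ell H(t)>0$. The strong maximum principle, applied also to limits of $s$-translates, shows that both components have positive infimum on the strip. So $t$ can be decreased, and $w\ge0$ persists down to $t=0$. Then $w$ vanishes on $z=0$, and hence everywhere. ∎

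## 3. The core

A *junction* is a symmetric solution $T$ with $T_2>T_1$ for $z>0$. Let $Y$ be the union of the rays $\theta=0,\pm2\pi/3$. By symmetry, $T_i$ is the largest component in the $i$-th sector of $\mathbb R^2\setminus Y$, the first sector being $-2\pi/3<\theta<0$.

### 3.1 Compactness and decay

Constants in this subsection are uniform for $\beta$ in bounded subsets of $[1,\infty)$.

By Lemma 2.1, $\Delta T$ is uniformly bounded. So translates of junctions $T_n$ with $\beta_n\to\beta$ subconverge in $C^1_{\rm loc}$ to a solution $u$ for $\beta$. This includes $\beta=1$: then $S(T_n)\to1$, and summing the equations identifies the weak limit of $P(T_n)$ with $|u|^2$.

The linearized equation behaves equally well. If $L_T\phi=f$ and $p=P'(T)\phi$, then

$$\Delta\phi_i+(2T_i-P)\phi_i-T_ip=f_i,\qquad S(\phi)=\nu p,$$
$$-\nu\Delta p+(S(T)+\nu P)p=2T\cdot\phi-S(f).$$

For $\phi$ of polynomial growth, comparison in the last equation gives

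$$|p(x)|\le C\sup_ye^{-\delta|x-y|}(|\phi|+|f|)(y). \tag{2}$$

Thus local estimates are uniform as $\beta\to1$. The linear equations pass to that limit whenever the limiting right side has $S(f)=0$.

**Lemma 3.1.** *Let $T_n$ be junctions with $\beta_n\to\beta\in[1,\infty)$.*

*(a) If $x_n$ lies in sector $i$ and $\operatorname{dist}(x_n,Y)\to\infty$, then $T_n(x_n+\cdot)\to\mathbf e_i$ in $C^1_{\rm loc}$.*

*(b) If $s_n\to\infty$, then $T_n(s_n+s,z)\to H(z)$ in $C^1_{\rm loc}$.*

*(c) A subsequence converges in $C^1_b(\mathbb R^2)$ to a junction.*

*(d) A symmetric solution that is sufficiently $C^1_b$-close to a junction, with nearby $\beta$, is a junction.*

*Proof.* (a) Take $i=1$, and let $u$ be a limit. For $j=2,3$ we have $u_1\ge u_j$ and

$$\operatorname{div}\big(u_1^2\nabla(u_j/u_1)\big)=u_1u_j(u_1-u_j)\ge0.$$

By (L), $u_j\equiv0$ or $u_j\equiv u_1$. So $u_1$ satisfies a scalar logistic equation and has positive infimum. It is therefore constant, and $P=u_1$. (For $\beta=1$, use $S=1$.)

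In sector 1, $T_{n,1}-T_{n,j}$ is positive and satisfies $\Delta v+(T_{n,1}+T_{n,j}-P)v=0$. Normalizing and using Harnack's inequality, we obtain a positive $v$ with $\Delta v+u_jv=0$ on $\mathbb R^2$. This forces $u_j=0$.

(b) A limit $u$ is even, satisfies $u_3\le u_1,u_2$, and by (a) has uniform limits $\mathbf e_1,\mathbf e_2$. With $m=u_1+u_2$,

$$\operatorname{div}\big(m^2\nabla(u_3/m)\big)=u_3(u_1^2+u_2^2-mu_3)\ge0.$$

So $u_3=0$ by (L), and Lemma 2.3 applies.

(c) A local limit $T$ inherits the asymptotics (a) and (b) by a diagonal argument. Hence the convergence is uniform. The strong maximum principle gives $T_2>T_1$ for $z>0$.

(d) Let $T$ be the junction and $\tilde T$ the nearby solution. Consider the part of $\{z>0\}$ where $T_1+T_2\ge\frac1{2(1+2\beta)}$. There, (a), (b) and Hopf's lemma give $\ell T\ge\delta\min(z,1)$, so $\ell\tilde T>0$. On the remaining part, $\ell\tilde T$ satisfies a linear equation with potential $\tilde T_1+\tilde T_2-P(\tilde T)\le-\delta$. The maximum principle finishes the proof. ∎

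**Lemma 3.2.** *Every junction satisfies*

$$|T-H|+|P(T)-P(H)|\le Ce^{-\delta|x|}\qquad(s\ge0).$$

*Also $|H'|+|H''|+|P(H)'|\le Ce^{-\delta|z|}$.*

*Proof.* Let $\phi$ be bounded with $L_T\phi=0$. Let $d$ be the distance to $Y$; if $\phi$ is even, $d$ may instead be the distance to the two rays $\theta=\pm2\pi/3$. We claim that for small $\delta$ and large $R$,

$$|\phi(x)|\le\tfrac12\sup_ye^{-\delta|x-y|}|\phi(y)|\qquad\text{if }d(x)\ge R.$$

Otherwise take counterexamples with $\delta_n\to0$ and $R_n\to\infty$, and normalize the supremum to $1$. By Lemma 3.1 and (2), the limit is a nonzero bounded element of $\ker L_{\mathbf e_i}$, or an even one of $\ker L_H$. An even function has $\ell\phi(s,0)=0$, so both contradict Lemma 2.2.

Multiply the claimed inequality by $e^{\delta\min(d(x),N)}$, take suprema, and let $N\to\infty$. This gives $|\phi|\le Ce^{-\delta d}\|\phi\|_\infty$. By (2), the same bound holds for $p$. Apply this to $\partial_zT$ and to the even function $\partial_sT$, and integrate. The bound on $H''$ follows from the equation for $H$. ∎

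### 3.2 Nondegeneracy

Fix a smooth $\chi\ge0$ that is even in $z$, vanishes near $0$, and is supported in $|\theta|\le5\pi/12$. For $r\ge1$ we require that $\chi$ depend only on $\theta$ and that its three rotations sum to $1$. Define

$$E[f]=\sum_{j=0}^2\sigma^j(\chi f)\circ\mathcal R^{-j},\qquad Jh=E[h(s)H'(z)].$$

To first order, $T-Jh$ is the junction with each arm displaced by $h$. Given a continuous function $q$ on $[0,\infty)$, let $h_q''=q$ with $h_q(0)=h_q'(0)=0$. Define $K$ by

$$L_TJh_q=Jq+Kq.$$

Thus $Kq$ is the sum of the three equivariant copies of

$$2\nabla\chi\cdot\nabla(h_qH')+h_qH'\Delta\chi+\chi h_q\big(F'(T)-F'(H)\big)H'.$$

By Lemma 3.2, uniformly for bounded $\beta$,

$$|Kq(x)|\le Ce^{-\delta r}\sup_{[0,r]}|q|. \tag{3}$$

Let $X_m$ be the space of continuous equivariant maps with finite norm $\sup\langle r\rangle^m|\phi|$. Let $D_m=\{\phi\in X_m:\Delta\phi\in X_m\}$. A superscript "sym" denotes the symmetric subspace. Define $\mathcal L_T:D_3\to X_3$ by

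$$\mathcal L_T\phi=L_T\phi-(J+K)q=L_T(\phi-Jh_q),\qquad q(s)=\ell\phi(s,0).$$

We call $T$ *nondegenerate* if $\mathcal L_T$ is injective. On symmetric maps, $q=0$ and $\mathcal L_T=L_T$.

**Lemma 3.3.** *The operator $\mathcal L_T$ is Fredholm of index $0$. So is $L_T:D_m^{\rm sym}\to X_m^{\rm sym}$ for each $m\ge0$.*

*Proof.* By (3), $\phi\mapsto Kq$ is compact. For $\mu\ge0$ let $\mathcal M_\mu\phi=L_T\phi-Jq-\mu\phi$. For some $C,R$,

$$\|\phi\|_{X_m}\le C\Big(\|\mathcal M_\mu\phi\|_{X_m}+\sup_{B_R}|\phi|\Big).$$

Otherwise the weighted suprema of a sequence of counterexamples are almost attained at points $x_n\to\infty$. Translating and normalizing there contradicts Lemma 2.2. So every $\mathcal M_\mu$ is semi-Fredholm. It is invertible for large $\mu$, and the index is constant in $\mu$. The same argument applies on the symmetric subspaces. ∎

The rest of this section proves the following.

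**Proposition 3.4.** *A nondegenerate junction exists for all $\beta>1$ outside a set $\mathcal E$ that is finite in each bounded interval.*

### 3.3 The case $\beta=1$

Identify $\mathbb R^2$ with $\mathbb C$. Let $\sqrt3\,(a_1,a_2,a_3)=(e^{-i\pi/3},e^{i\pi/3},-1)$, and put

$$T^*_j(x)=e^{a_j\cdot x}\Big/\sum_le^{a_l\cdot x}.$$

In the coordinate $Z=\sqrt3\sum u_ja_j$ on $\{S=1\}$, the equation reads

$$3\Delta Z+Z-\bar Z^2-2|Z|^2Z=0. \tag{4}$$

Put $\partial=\sqrt3(\partial_s-i\partial_z)$, so that $\partial\bar\partial=3\Delta$. Direct differentiation shows that $T^*$ satisfies

$$\bar\partial Z+\bar Z+Z^2=0,\qquad \partial Z-1+|Z|^2=0.$$

These equations imply (4), so $T^*$ is a junction. This profile is due to Kakimoto and Sakai [KS]. Geng [Ge] used a calibration, like the one below, to classify the energy minimizers of (4).

**Lemma 3.5.** *$L_{T^*}$ has no nonzero bounded equivariant kernel element, and $T^*$ is nondegenerate.*

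*Proof.* Expanding the squares gives

$$|\bar\partial Z+\bar Z+Z^2|^2+2\big|\partial Z-1+|Z|^2\big|^2=9|\nabla Z|^2+W(Z)+6\det\nabla Z+\operatorname{Re}\big[\bar\partial(Z^2+2Z\bar Z^2)-4\partial Z\big],$$

where $W=2-3|Z|^2+2\operatorname{Re}Z^3+3|Z|^4$. The last two terms are null Lagrangians, and the first two have Euler–Lagrange equation (4). The second variation at $T^*$ therefore gives, for compactly supported $\varphi$,

$$\int|\bar\partial\varphi+\bar\varphi+2Z\varphi|^2+2|\partial\varphi+2\operatorname{Re}(\bar Z\varphi)|^2=-9\int\varphi\cdot L_{T^*}\varphi.$$

Let $\Phi$ be a bounded kernel element and take $\varphi=\zeta\Phi$. The right side equals $9\int|\nabla\zeta|^2|\Phi|^2$, which tends to $0$ for the cutoffs in (L). So both squares vanish for $\Phi$, and $|\nabla\Phi|\le C|\Phi|$. Equivariance forces $\Phi(0)=0$. Hence $\Phi=0$.

Now let $\mathcal L_{T^*}\phi=0$ and $h=h_q$. Since $q=O(s^{-3})$, we have $h=as+O(1)$ for some $a$. Then $\phi-Jh+a\,\partial_\theta T^*$ is a bounded equivariant kernel element of $L_{T^*}$, so it vanishes. Applying $\ell$ on the positive axis gives

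$$h''=\chi(s,0)\,\ell H'(0)\,h-a\,s\,\ell\partial_zT^*(s,0),\qquad h(0)=h'(0)=0.$$

The coefficient of $h$ is nonnegative, and $\ell\partial_zT^*(s,0)>0$. Hence $ah\le0$. Together with $h=as+O(1)$, this forces $a=0$. Then $h=0$ and $\phi=0$. ∎

**Lemma 3.6.** *$T^*$ is the only junction for $\beta=1$.*

*Proof.* For a junction $T$, put $m=T_2-T_1$ and $n=T_3$. Then

$$2\Delta m+m(1-3n^2-m^2)=0,\qquad 2\Delta n+n\big((1-n)(3n-1)-m^2\big)=0.$$

Let $m_0=\ell H=\tanh(z/2)$. The ratio $m/m_0$ is smooth and bounded on $\mathbb R^2$, and

$$2\operatorname{div}\big(m_0^2\nabla(m/m_0)\big)=mm_0(3n^2+m^2-m_0^2).$$

Applying (L) to $(m/m_0-1)^+$ gives $m\le m_0$ for $z\ge0$.

From now on we work in $z\ge0$. Put $y=(\sqrt3s+z)/2$ and $\hat z=\min(z,1)$. By Lemma 3.1, $(m,n)$ approaches, uniformly in $C^1$,

- $(0,1)$ as $y\to-\infty$;
- $(m_0,0)$ as $y\to+\infty$;
- $(H_2(y),H_1(y))$ as $z\to\infty$.

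The strong maximum principle and Hopf's lemma then give, for each $R$,

$$m\ge\delta\hat z,\ \ 1-n\ge\delta\quad(y\ge-R);\qquad m_0-m\ge\delta\hat z,\ \ n\ge\delta\quad(y\le R). \tag{5}$$

Let $(\tilde m,\tilde n)$ come from a second junction, evaluated at $(s+2t/\sqrt3,z)$ with $t\ge0$. Then $w=(\tilde m-m,\ n-\tilde n)$ satisfies $\Delta w+Mw=0$ with nonnegative off-diagonal entries. On $z=0$ we have $w_1=\partial_zw_2=0$.

Fix $R$ large. On $y<-R-t$, $M$ is close to $-I$. On $y>R$, it is close to $\frac12\operatorname{diag}(1-3m_0^2,-1-m_0^2)$. So (MP) applies in both regions. In the second we take $\xi=(m_0+\lambda\cos z,1)$ with $\lambda>0$ small, using

$$\big(\partial_z^2+\tfrac12(1-3m_0^2)\big)\xi_1=-m_0^3-\tfrac\lambda2(1+3m_0^2)\cos z\le-\delta.$$

Thus $w\ge0$ as soon as $w\ge0$ on the strip $-R-t\le y\le R$. For large $t$ this follows from (5), by splitting the strip at $y=-t/2$.

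Suppose $w\ge0$ for some $t>0$. The limit as $z\to\infty$, the strong maximum principle and Hopf's lemma give $w_1\ge\delta\hat z$ and $w_2\ge\delta$ on the strip. So $t$ can be decreased, and $w\ge0$ at $t=0$. Exchanging the two junctions proves that they are equal. ∎

### 3.4 The case of $\beta$ close to $1$

**Lemma 3.7.** *For $\beta>1$ close to $1$ there is exactly one junction, and it is nondegenerate.*

*Proof.* Write $u=w+\frac13(1-\nu+\nu P)(1,1,1)$ with $S(w)=0$. Regard $(w,P)\in C^1_b\times C_b$, with the symmetries imposed, as the unknown. Let $\Pi_0$ be the orthogonal projection onto $\{S=0\}$. The equation is equivalent to

$$w=(1-\Delta)^{-1}\big[w+\Pi_0(u_i(u_i-P))_i\big],$$
$$P=(1-\nu\Delta)^{-1}\big[|w|^2+\tfrac13(1-\nu+\nu P)^2+\nu P(1-P)\big].$$

The operator $(1-\nu\Delta)^{-1}$ has norm $1$ on $C_b$. As $\nu\to0$, it converges in operator norm to the inclusion $C_b^1\to C_b$. So the right sides and their $(w,P)$-derivatives are continuous up to $\nu=0$.

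At $\nu=0$, the linearization at $T^*$ is invertible by Lemmas 3.3 and 3.5. The implicit function theorem gives a unique nearby solution for small $\nu$. It is a junction by Lemma 3.1(d). Conversely, Lemmas 3.1(c) and 3.6 show that all junctions tend to $T^*$ in $C^1_b$ as $\beta\to1$. The second equation then gives $P\to|T^*|^2$ uniformly. This proves existence and uniqueness.

Suppose $\mathcal L_{T_n}\phi_n=0$, with $\|\phi_n\|_{X_3}=1$ and $\beta_n\to1$. By (2) and (3), $\phi_n$ is bounded in $D_3$. If the weighted suprema are almost attained at points tending to infinity, we contradict Lemma 2.2. Otherwise $\phi_n$ has a nonzero local limit. Passing to the limit in $L_{T_n}(\phi_n-Jh_{q_n})=0$ then contradicts Lemma 3.5. ∎

### 3.5 Proof of Proposition 3.4

We use a parity form of analytic continuation, an idea going back to Dancer (see [BT]).

The operator $L_0$ is invertible on even functions with a small exponential weight. By the analytic implicit function theorem and Lemma 2.3, $H=H_\beta$ depends analytically on $\beta$, with variations in that weighted space. Write $T=E[H_\beta]+\psi$. Then $\Delta T+F(T)\in X_5^{\rm sym}$ and the operator $\mathcal L_T$ depend analytically on $(\beta,\psi)\in(1,\infty)\times D_5^{\rm sym}$.

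Let $\mathcal J$ be the set of pairs $(\beta,\psi)$ that give junctions, and let $\mathcal N\subset\mathcal J$ consist of the nondegenerate ones. By Lemmas 3.1 and 3.2, $\mathcal J$ accounts for every junction and is open in the zero set of $\Delta T+F(T)$. By the same lemmas, the projection $\mathcal J\to(1,\infty)$ is proper.

Fix a base point in $\mathcal J$ and complexify. By Lemma 3.3 and Lyapunov–Schmidt reduction, the nearby zero set is a finite-dimensional analytic germ $\mathcal Z$. On it, $\mathcal L_T$ fails to be injective exactly where a holomorphic determinant $D$ vanishes. Where $D\ne0$, the implicit function theorem makes $\mathcal Z$ locally a graph over $\beta$.

It follows that the irreducible components of $\mathcal Z$ not contained in $\{D=0\}$ are finitely many curves. Away from the base point, they are disjoint and $D\ne0$ on them. A curve that is not invariant under conjugation has no real point other than the base point. On an invariant curve, conjugation lifts to an antiholomorphic involution of the normalizing disc, so the real points form exactly two half-branches.

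Thus, in a punctured neighbourhood of any point of $\mathcal J$, the set $\mathcal N$ consists of an even number of half-branches. On each of them $\beta$ is strictly monotone.

Let $N(\beta)$ be the number of nondegenerate junctions, and fix $\beta_0>1$. The fibre of $\overline{\mathcal N}$ over $\beta_0$ is compact and discrete, hence finite. By properness, $N$ is finite and constant on each side of $\beta_0$ near $\beta_0$, where it counts the half-branches leaving to that side. The two values have the same parity. This parity is locally constant in $\beta_0$, and it is odd near $1$ by Lemma 3.7. So $\mathcal E=\{\beta:N(\beta)=0\}$ has no accumulation point in $[1,\infty)$. ∎

## 4. Selection of the rotation speed

Consider a curve $\theta=g(\rho)$ leaving the origin, with $g(0)=0$. Let $y$ be the sine of the angle from the radial direction to its tangent, and put $v=\rho\sqrt{1-y^2}$. Then $g'=y/v$, the curvature is $(\rho y)'/\rho$, and $v$ is the scalar product of the position with the unit tangent.

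The rotating interface will satisfy "curvature $+\ \Omega v=1+\eta$", where $\eta$ is a perturbation. That is,

$$(\rho y)'=\rho\big(1+\eta-\Omega\rho\sqrt{1-y^2}\big),\qquad y(0)=0. \tag{6}$$

**Lemma 4.1.** *Let $\lambda>0$ be small, and let $\eta$ be continuous on $[0,\infty)$ with $|\eta|\le\lambda(1+1/\rho)$. There is exactly one $\Omega=\Omega(\eta)>0$ for which $y$ is global and $0<y<1$ on $[1,\infty)$. Both $\Omega$ and $y$ depend continuously on $\rho\eta$, for locally uniform convergence. In particular, $\Omega\to\Omega_*:=\Omega(0)$ as $\lambda\to0$. Moreover,*

$$C^{-1}\min(\rho,1)\le v\le C\min(\rho,1),\qquad|\Omega v-1|\le C(\lambda+1/\rho). \tag{7}$$

*Proof.* For $\Omega\ge0$, the integral form of (6) has a unique local solution, which continues while $|y|<1$. It satisfies

$$y'=1+\eta-y/\rho-\Omega v,\qquad -\Omega\rho^2/3-\lambda(1+\rho/2)\le y-\rho/2\le\lambda(1+\rho/2).$$

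So $y$ cannot reach $-1$. It can reach $1$ only at $\rho>3/2$, and then $y'>0$ there. If $y(\rho)\le0$ at some $\rho\ge1$, then $\Omega\rho\ge5/4$. Hence $y'<0$ at every zero from that point on, and $y$ stays negative afterwards.

There are therefore three exclusive cases:

- (I) $y$ reaches $1$;
- (II) $y<0$ somewhere on $[1,\infty)$;
- (III) $0<y<1$ on $[1,\infty)$.

Cases (I) and (II) are open in $(\Omega,\rho\eta)$. The value $\Omega=0$ is in case (I). Large $\Omega$ is in case (II), because $y\le0.9$ on $[1,3/2]$ and $y'$ is very negative there while $y\ge0$. By connectedness, (III) occurs.

By comparison, $y$ is strictly decreasing in $\Omega$. Suppose $\Omega_1<\Omega_2$ are both in case (III). Then $v_1\le v_2$ on $[1,\infty)$, while

$$\Omega_j\int_0^\rho t\,v_j\,dt=\int_0^\rho t(1+\eta)\,dt-\rho y_j.$$

The integral on the right grows quadratically. Dividing by it and letting $\rho\to\infty$ gives $1/\Omega_1\le1/\Omega_2$, a contradiction. So $\Omega(\eta)$ is unique and separates (I) from (II). Openness of these two cases gives continuity.

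For (7), put $m=\rho y$ and $\kappa=1+\eta-\Omega v$. Then $m'=\rho\kappa$ and $vv'=\rho(1-m\kappa)$.

If $\Omega v>1+3\lambda$ at some $\rho\ge1$, then $v$ increases and $m'\le-\lambda\rho$ from there on. This contradicts $m>0$. So $v\le C$, and $m\ge\rho/2$ for $\rho\ge C$.

If $\Omega v<1-2\lambda-4/\rho_1$ at some $\rho_1\ge C$, then $m\kappa\ge2$ and $vv'\le-\rho$ from there on. This contradicts $v>0$.

On bounded intervals, the lower bound for $v$ follows by continuity from the case $\eta=0$. ∎

## 5. Construction of the rotating wave

Fix $\beta>1$ and a nondegenerate junction $T$. Since $G(H)=H_1H_2(-1,1,0)$, we have $\int\Psi\cdot G(H)>0$. By the implicit function theorem, we may therefore use the front speed $\varepsilon>0$ as the parameter in place of $\gamma$, with $\gamma\asymp\varepsilon$. With $F_\varepsilon=F+\gamma G$, the front satisfies

$$H_\varepsilon''-\varepsilon H_\varepsilon'+F_\varepsilon(H_\varepsilon)=0,$$

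and $H_\varepsilon-H=O(\varepsilon e^{-\delta|z|})$ together with its derivatives. We must solve

$$\mathcal S(U):=\Delta U-\omega U_\theta+F_\varepsilon(U)=0.$$

Put $\Lambda=|\log\varepsilon|$, and write $\tilde O(\varepsilon^j)$ for $O(\varepsilon^j\Lambda^C)$. For functions of $x$ or of $r$, use the norm

$$\|f\|=\sup\frac{|f|}{\langle r\rangle^{-3}+\varepsilon^{1/2}}.$$

### 5.1 The arms

Let $q(r)$ be continuous with $\|q\|\le\Lambda\varepsilon$. All estimates below are uniform in $q$. Apply Lemma 4.1 with $\eta(\rho)=q(\rho/\varepsilon)/\varepsilon$ and $\lambda=\Lambda\varepsilon^{1/2}$, and dilate the curve by $1/\varepsilon$.

We obtain a $C^2$ curve $\Gamma$, again written $\theta=g(r)$. Let $X(r)$ be its point at radius $r$, $\mathbf t$ its unit tangent, and $\kappa$ its curvature. With $\omega=\Omega(\eta)\varepsilon^2$,

$$\kappa+\omega X\cdot\mathbf t=\varepsilon+q,\qquad \omega X\cdot\mathbf t=O(\varepsilon),\qquad\kappa=\tilde O(\varepsilon),\qquad|g'|\le C(\varepsilon+1/r). \tag{8}$$

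The *arms* are $\Gamma,\mathcal R\Gamma,\mathcal R^2\Gamma$. In $r\ge\Lambda^3/2$ they have disjoint embedded normal tubes of half-width $3\Lambda^2$.

To see this, take two points on the arms at distance at most $6\Lambda^2$. Their values of $g$ differ by $o(1)$, by (8). Their polar angles differ by $O(\Lambda^2/r)$ modulo $2\pi$. So they lie on the same arm, and their values of $g$ differ by $O(\Lambda^2/r)$. The arc between them has length $O(\Lambda^2)$: use (7) where $\varepsilon r\le2$, and the monotonicity of $g$ where $\varepsilon r\ge1$. Since $\kappa\Lambda^2\to0$, their normal segments do not meet.

In the tube of $\Gamma$, let $d$ be the signed distance, positive towards increasing $\theta$. Let $\hat r$ be the radius of the nearest point of $\Gamma$. With $\kappa$ and $X\cdot\mathbf t$ evaluated at $\hat r$,

$$\Delta d=-\frac\kappa{1-\kappa d},\qquad\partial_\theta d=X\cdot\mathbf t. \tag{9}$$

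### 5.2 The approximate solution

Cut off $H_\varepsilon$ in $\Lambda^2\le|z|\le2\Lambda^2$ to obtain $\hat H$, equal to $\mathbf e_1$ or $\mathbf e_2$ for $|z|\ge2\Lambda^2$. The resulting errors are smaller than any power of $\varepsilon$.

For $r\ge\Lambda^3$, let $A^{\rm out}=\hat H(d)$ in the tube of $\Gamma$. Extend it equivariantly, and by the constants $\mathbf e_i$ between the tubes. Let $B^{\rm out}q=q(\hat r)\hat H'(d)$, extended equivariantly and by zero. By (8) and (9),

$$\mathcal S(A^{\rm out})=-B^{\rm out}q+\tilde O(\varepsilon^2).$$

For $r\le2\Lambda^3$, let

$$A^{\rm in}=T-Jh+E[H_\varepsilon-H],\qquad h=h_q+\varepsilon s^2/2.$$

Then $A^{\rm in}-T=\tilde O(\varepsilon)$, so $\mathcal S(A^{\rm in})=L_T(A^{\rm in}-T)+\gamma G(T)+\tilde O(\varepsilon^2)$. The front equation gives $L_0(H_\varepsilon-H)+\gamma G(H)=\varepsilon H'+O(\varepsilon^2)$. Also $L_TJh=(J+K)(q+\varepsilon)$. The two terms $\varepsilon E[H']$ cancel, and Lemma 3.2 and (3) yield

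$$\mathcal S(A^{\rm in})=-(J+K)q+O(\varepsilon e^{-\delta r})+\tilde O(\varepsilon^2).$$

We next compare the two approximations. Integrating (8) shows that, for $r\le3\Lambda^3$, the tangent angle of $\Gamma$ is $h'(r)+\tilde O(\varepsilon^2)$. Hence, in that part of the tube,

$$d=z-h(s)+\tilde O(\varepsilon^2),\qquad\nabla d=(-h'(s),1)+\tilde O(\varepsilon^2).$$

So $A^{\rm in}-A^{\rm out}=\tilde O(\varepsilon^2)$ in $C^1$ on $\Lambda^3\le r\le2\Lambda^3$.

Let $\zeta(r)$ be a cutoff that passes from $1$ to $0$ across this annulus. Set

$$A=\zeta A^{\rm in}+(1-\zeta)A^{\rm out},\qquad B=\zeta(J+K)+(1-\zeta)B^{\rm out}.$$

For fixed $\Gamma$, $B$ is a linear operator. It is uniformly bounded both for $\|\cdot\|$ and for the supremum norm. We have proved

$$\|\mathcal S(A)+Bq\|\le C\varepsilon. \tag{10}$$

### 5.3 The linear problem

We seek $U=A+\phi$, and tie the curve to $\phi$ by the feedback condition $q=\ell\phi\circ X$. This leads to the operator

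$$\mathcal L\phi=\Delta\phi-\omega\phi_\theta+F_\varepsilon'(A)\phi-B(\ell\phi\circ X).$$

Its domain consists of the equivariant $\phi\in C_b$ with $\Delta\phi-\omega\phi_\theta\in C_b$. The last term damps the translation mode of each arm.

**Lemma 5.1.** *For small $\varepsilon$, $\mathcal L$ is a bijection onto the equivariant maps in $C_b$, and $\|\phi\|\le C\|\mathcal L\phi\|$.*

*Proof.* For $\mu>0$, the operator $\mu-\Delta+\omega\partial_\theta$ has an inverse of norm at most $1/\mu$ on $C_b$. It is the Laplace transform of the heat semigroup composed with rotation. So $\mathcal L-\mu_0$ is invertible for some fixed large $\mu_0$. We claim that for some $C,R$, all small $\varepsilon$, and all $\mu\in[0,\mu_0]$,

$$\|\phi\|\le C\Big(\|(\mathcal L-\mu)\phi\|+\sup_{B_R}|\phi|\Big). \tag{11}$$

Otherwise there are $\varepsilon_n\to0$ and $\phi_n$ with $\|\phi_n\|=1$ and $\|(\mathcal L-\mu_n)\phi_n\|\to0$, whose norms are almost attained at points $x_n\to\infty$. Return to the non-rotating frame by setting

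$$\varphi_n(r,\theta,t)=\phi_n(r,\theta+\omega_nt)/|\phi_n(x_n)|.$$

Near $(x_n,0)$, these functions are bounded and satisfy heat equations with bounded right sides. The weight is asymptotically constant on balls of fixed radius about $x_n$. So translates of $\varphi_n$ subconverge locally uniformly to a nonzero bounded $\varphi$ on $\mathbb R^2\times\mathbb R$.

By (8), the rotating arms have curvature and normal velocity tending to zero uniformly. There are two cases.

- The distance from $x_n$ to the arms tends to infinity. Then $A\to\mathbf e_i$, the term involving $B$ disappears, and $\varphi$ satisfies the first equation of Lemma 2.2.
- That distance stays bounded. By equivariance, assume the arm is $\Gamma$. Centre the coordinates at its nearest point and align them with its tangent. On compact sets of space-time, the signed distance tends to $z$ and the nearest-point map tends to $(s,z)\mapsto(s,0)$. Thus $A\to H$ and, by (3), the term involving $B$ tends to $H'(z)\,\ell\varphi(s,0,t)$. So $\varphi$ satisfies the second equation of Lemma 2.2.

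Both cases are impossible, which proves (11). Hence $\mathcal L-\mu$ is semi-Fredholm for $0\le\mu\le\mu_0$, and $\mathcal L$ has index $0$.

Finally, suppose $\varepsilon_n\to0$, $\|\phi_n\|=1$ and $\|\mathcal L\phi_n\|\to0$. By (11), a subsequence has a nonzero local limit $\phi$, with $|\phi|\le\langle r\rangle^{-3}$. Locally, $A\to T$ and $X(r)\to(r,0)$. So $\mathcal L_T\phi=0$, contradicting nondegeneracy. ∎

### 5.4 The fixed point

Let $Q$ be the quadratic part of $F_\varepsilon$, so that $\|Q(\phi)\|\le C\|\phi\|^2$. Consider the convex set of continuous pairs $(q,\phi)$, with $\phi$ equivariant and $\|q\|,\|\phi\|\le\Lambda\varepsilon$. It is closed for locally uniform convergence. Given such a pair, construct $\omega,\Gamma,A,B,\mathcal L$ from $q$, and define

$$\tilde\phi=-\mathcal L^{-1}\big(\mathcal S(A)+Bq+Q(\phi)\big),\qquad\tilde q=\ell\tilde\phi\circ X.$$

By (10) and Lemma 5.1, $\|\tilde\phi\|+\|\tilde q\|\le C\varepsilon$. So the set is mapped into itself. The image is relatively compact by interior elliptic estimates.

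The map is also continuous. Along a convergent sequence of pairs, Lemma 4.1 gives convergence of $\omega$, and of $\Gamma$ and $A$ in $C^2_{\rm loc}$. Every limit of the corresponding $\tilde\phi$ then solves the limiting linear problem, whose solution is unique.

The Schauder–Tychonoff theorem gives a fixed point. There the two terms involving $B$ cancel. So $U=A+\phi$ satisfies $\mathcal S(U)=0$, and

$$|U-A|\le C\varepsilon,\qquad\omega=(\Omega_*+o(1))\varepsilon^2. \tag{12}$$

By elliptic regularity, $U$ is smooth.

For positivity, note that $P(U)\ge\frac1{1+2\beta}-o(1)$ by Lemma 2.1. Each component satisfies

$$\Delta U_i-\omega\partial_\theta U_i+\big(U_i-P(U)+O(\varepsilon)\big)U_i=0.$$

The potential is at most $-\delta$ on $\{U_i<0\}$. The maximum principle, with a radial barrier at infinity, shows that this set is empty. The strong maximum principle gives $U_i>0$. This proves existence and assertion 1 of the theorem.

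## 6. The far field

The function $U(r,\theta+\omega t)$ is a bounded solution of the parabolic system for all time. So all its space and time derivatives are bounded. For fixed $\varepsilon$, all the derivatives $\partial_r^j\partial_\theta^lU$ are therefore bounded.

Given $r_n\to\infty$, the functions $U(r_n-\xi,\ g(r_n)+\omega t)$ subconverge in $C^\infty_{\rm loc}$ to a function $V(\xi,t)$ with

$$V_t=V_{\xi\xi}+F_\varepsilon(V),\qquad V(\xi,t+\tau)=\sigma V(\xi,t),\qquad\tau=\frac{2\pi}{3\omega}.$$

By (7), the arms converge to Lipschitz curves $\xi_j(t)=\xi_0(t-j\tau)$, $j\in\mathbb Z$, with

$$\xi_0(0)=0,\qquad\dot\xi_0=-\varepsilon(1+o(1)),\qquad\xi_{j+1}-\xi_j\asymp1/\varepsilon.$$

Here $o(1)$ refers to $\varepsilon\to0$ and is uniform over all such limits. By (12),

$$V=\sigma^jH(\xi-\xi_j(t))+O(\varepsilon), \tag{13}$$

where $\xi_j$ is the interface nearest to $\xi$. By interpolation, $V_\xi=\sigma^jH'(\xi-\xi_j)+o(1)$. We also have

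$$|V_\xi|+|V_{\xi\xi}|\le Ce^{-\delta\min_j|\xi-\xi_j(t)|}. \tag{14}$$

To prove (14), choose an inner product in which $F'(\mathbf e_i)$ is strictly dissipative. Outside a fixed neighbourhood of the interfaces, $|V_\xi|^2$ is then a subsolution of $\partial_t-\partial_\xi^2+\delta$. Compare it with $C(e^{-\delta'(\xi-\xi_j)}+e^{-\delta'(\xi_{j+1}-\xi)})$ for small $\delta'$, and use interior estimates for $V_{\xi\xi}$.

**Lemma 6.1.** *Let $\varepsilon$ be small and let $V$ be any such limit. Suppose that*

$$\Phi_t=\Phi_{\xi\xi}+F_\varepsilon'(V)\Phi,\qquad\Phi(\xi,t+\tau)=\sigma\Phi(\xi,t),$$

*and that $\Phi-a\xi V_\xi$ is bounded for some $a\in\mathbb R$. Then $a=0$, and $\Phi$ is a constant multiple of $V_\xi$.*

*Proof.* Since $\ell V_\xi(\xi_0(t),t)\ge\delta$, the equation

$$\dot b=\ell(\Phi-bV_\xi)(\xi_0(t),t)$$

has a solution on $\mathbb R$ with $b-a\xi_0$ bounded. Let $\vartheta$ be a smooth step from $0$ to $1$ on $[-1,1]$. Put

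$$\chi_j=\vartheta(\xi-\xi_j+\Lambda^2)-\vartheta(\xi-\xi_{j+1}+\Lambda^2),\qquad b_j(t)=b(t-j\tau),$$
$$\phi=\Phi-\sum_jb_j\chi_jV_\xi.$$

Then $\phi$ is bounded, $\phi(\xi,t+\tau)=\sigma\phi(\xi,t)$, and $\dot b=\ell\phi(\xi_0(t),t)$. In particular, $|b_j-b_{j-1}|\le C\tau\|\phi\|_\infty$.

Since $\sum\chi_j=1$, derivatives of the cutoffs enter the equation for $\phi$ only through these differences. By (14),

$$\phi_t=\phi_{\xi\xi}+F_\varepsilon'(V)\phi-\sum_j\dot b_j\chi_jV_\xi+O\big(\tau e^{-\delta\Lambda^2}\|\phi\|_\infty\big).$$

Here $\tau e^{-\delta\Lambda^2}\to0$. Suppose $\phi\ne0$ along a sequence $\varepsilon\to0$. Normalize $\phi$ and translate to points where its supremum is almost attained. The limit is a nonzero, bounded, $s$-independent solution of one of the equations in Lemma 2.2, which is impossible.

So $\phi=0$, and hence $b$ is constant and $\Phi=bV_\xi$. Since $b-a\xi_0$ is bounded, $a=0$. ∎

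**Every limit is a wave train.** Apply Lemma 6.1 to $\Phi=V_t$. It gives $V_t=c'V_\xi$ for a constant $c'$. By (13), $\ell V(\cdot,t)$ has a unique zero within distance $1$ of $\xi_0(t)$, and this zero is simple. It moves with velocity $-c'$, so $c'=\varepsilon(1+o(1))$. Thus $V=W(\omega t+k\xi)$, where $W$ is $2\pi$-periodic and

$$k^2W''-\omega W'+F_\varepsilon(W)=0,\qquad k=\omega/c'=(\Omega_*+o(1))\varepsilon. \tag{15}$$

**The limit is unique.** For every limit $V$, the function $\ell V(0,t)$ has positive derivative and changes sign on $|t|\le1/(2\varepsilon)$. So for large $r$, the function $\ell U(r,\cdot)$ has a unique zero $\Theta(r)$ within $\omega/(2\varepsilon)$ of $g(r)$. This zero is smooth in $r$, and $\Theta'=-\ell U_r/\ell U_\theta$.

Consider the limit set, as $r\to\infty$, of

$$\big(U(r,\Theta(r)+\cdot),\ \Theta'(r)\big)\in C^2(S^1)\times\mathbb R.$$

It is nonempty, compact and connected. It consists of pairs $(W,k)$ satisfying (15), with $\ell W(0)=0$ and $\ell W'(0)>0$.

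Each such pair is isolated in the limit set. Otherwise, normalized differences of pairs converge to some $(Z,a)\ne0$ with

$$k^2Z''-\omega Z'+F_\varepsilon'(W)Z+2kaW''=0,\qquad Z(\cdot+2\pi/3)=\sigma Z,\qquad\ell Z(0)=0.$$

Then $\Phi=Z(\omega t+k\xi)+a\xi W'(\omega t+k\xi)$ satisfies the hypotheses of Lemma 6.1, after a time shift. So $a=0$ and $Z$ is a multiple of $W'$. The condition $\ell Z(0)=0$ forces $Z=0$, a contradiction.

The limit set is therefore a single pair $(U_\infty,k)$, which proves assertion 2. Assertion 3 follows from (13), and assertion 4 follows from (12) and (15). With Proposition 3.4, this completes the proof of the theorem. ∎
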